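# Sixty-four randomized Hadamard transforms give optimal dimension reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $m$ prescribed rows of a product of 64 randomized Walsh–Hadamard transforms preserve an arbitrary subset of $\mathbb R^d$ as well as a Gaussian matrix does, up to an absolute constant. This gives Johnson–Lindenstrauss transforms and restricted isometries with the optimal number of rows and $O(d\log d)$ multiplication time, with no restriction on the parameters. The main step is an uncertainty principle for $HDHD'H$ that holds up to sparsity proportional to $d$.

## 1. Introduction

The Johnson–Lindenstrauss (JL) lemma maps $n$ points of $\mathbb R^d$ linearly into dimension $m=O(\varepsilon^{-2}\log n)$, preserving distances up to $1\pm\varepsilon$. The *fast JL problem*, going back to Ailon and Chazelle [1], asks for such a map that can be applied to a vector in time $O(d\log d)$. Its compressed-sensing counterpart asks for an equally fast matrix with $O(\varepsilon^{-2}s\log(ed/s))$ rows that preserves the norms of all $s$-sparse vectors up to $1\pm\varepsilon$. This is the restricted isometry property (RIP).

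### Previous results

*Optimal dimension, restricted range.* Ailon and Liberty [2] obtained optimal JL transforms running in time $O(d\log m)$ when $m\le d^{1/2-\alpha}$, for any fixed $\alpha>0$. Jain, Pillai, Sah, Sawhney and Smith [11] obtained time
$$O\big(d\log d+\min\{d\log n,\ \varepsilon^{-2}\log^2n\,(\log\log n)^2\log^3d\}\big).$$
This is $O(d\log d)$ for $\log n\le\varepsilon\sqrt d/\operatorname{polylog}d$. See [5, 8] for further developments. Fandina, Høgsgaard and Larsen [8] record the lack of an unrestricted $O(d\log d)$ or $O(d\log m)$ solution. Ailon and Rauhut [3] proved optimal RIP for products of randomized Hadamard transforms at sparsity below $\sqrt d$. They left open whether this restriction can be removed.

*Unrestricted range, extra logarithms.* Subsampled Hadamard matrices satisfy RIP with logarithmically more rows than optimal [10, 16]. For fixed $\varepsilon$, Burstein, Iosevich and Krause [4] recently reached $O(s\log(2s)\log(ed/s))$ rows. Krahmer and Ward [12] convert such bounds into JL bounds, again with extra logarithms.

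*General sets.* Let $w(T)=\mathbb E\sup_{x\in T}\langle\gamma,x\rangle$ be the Gaussian width of a set $T$ of unit vectors. By Gordon's theorem [9], Gaussian matrices need only $O(\varepsilon^{-2}(w(T)^2+1))$ rows. Hadamard constructions lose a factor $\log^4d$ in [15], and a factor $\log^4(e+w(T)/\varepsilon)$ in recent work of Sun and Xu [19]. Question I of [19] asks whether they can attain the Gaussian bound.

### Results

Let $d$ be a power of two, which can be arranged by padding with zeros. Let $H$ be the normalized Walsh–Hadamard matrix. It is symmetric and orthogonal, with entries $\pm d^{-1/2}$. Let $D_1,\dots,D_{64}$ be independent diagonal matrices of independent uniform signs. For a set $S$ of $m\geq1$ coordinates, let $P_S$ be restriction to $S$, and put
$$\Phi=\sqrt{d/m}\;P_S\,HD_1HD_2\cdots HD_{64}.$$
Sampling $\Phi$ takes $64d$ random bits. Both $\Phi$ and $\Phi^{\mathsf T}$ can be applied in $O(d\log d)$ arithmetic operations. Write $|\cdot|$ for the Euclidean norm, and set $\pi_d=\frac1{100}\exp(-d^{1/20})$.

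**Theorem 1.** There is an absolute constant $C$ such that for every $d$, every $S$, every nonempty set $T$ of unit vectors and every $u\ge1$,
$$\sup_{x\in T}\big||\Phi x|-1\big|\le C\,\frac{w(T)+u}{\sqrt m}$$
with probability at least $1-e^{-u^2}-\pi_d$.

**Corollary 2.** Let $0<\varepsilon,\zeta<1/3$. Each of (a) and (b) holds with probability at least $1-\zeta-\pi_d$.

(a) If $m\ge C\varepsilon^{-2}\log(n/\zeta)$, then $\Phi$ preserves all distances among $n$ given points up to $1\pm\varepsilon$.

(b) If $m\ge C\varepsilon^{-2}(s\log(ed/s)+\log(1/\zeta))$, then $\Phi$ preserves the norms of all $s$-sparse vectors up to $1\pm\varepsilon$.

Moreover, for all $d,n,\varepsilon$ there is a JL transform into dimension $m=O(\varepsilon^{-2}\log n)$, with success probability at least $2/3$, that runs in time $O(d\log m)$.

This settles the fast JL and fast RIP problems and answers the question of Sun and Xu. The constants are large, and we have not optimized them. Section 6 shows that Theorem 1 is false with 3 in place of 64.

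The main new ingredient is the next theorem. Let $\Sigma_s$ be the set of $s$-sparse vectors of norm at most one.

**Theorem 3.** There is an absolute constant $C_0$ such that, for independent sign matrices $D,D'$, with probability at least $1-\pi_d/16$ the matrix $Q=HDHD'H$ satisfies
$$\sup_{x,y\in\Sigma_s}\langle Qx,y\rangle\le C_0(s/d)^{1/25}\qquad(1\le s\le d).\tag{1}$$

### Method

We start from the idea behind Schechtman's Kashin splitting [17]. A vector that is not spread out is close to a sparse vector, and sparse vectors are few enough for a union bound. We apply this dichotomy to the intermediate vectors $Hx$ and $Hy$. Their bounded parts are handled by concentration. Their peaks are sparse, but occur at unboundedly many heights, so summing over heights would lose an unbounded factor. Lemmas 5 and 6 treat all heights together without this loss.

Iterating $HD$ comes from [2, 3]. Lemma 4 uses Maurey's empirical method, as in [10, 16].

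## 2. Notation and standard tools

The constants $c,C$ and those implicit in $\lesssim$ are absolute. We write $|x|_1,|x|_\infty$ for vector norms and $\|X\|_p$ for the $L_p$ norm of a random variable. The coordinatewise product is $x\odot y$, and scalar functions act on vectors coordinatewise. Put
$$|x|_{(s)}=\sup_{v\in\Sigma_s}\langle v,x\rangle.$$
The letters $\xi,\xi'$ denote independent uniform sign vectors, and $\gamma$ denotes a standard Gaussian vector.

We use volumetric nets, the Hoeffding and Khintchine inequalities, symmetrization, the contraction principle, and the following results. For (T1)–(T4), see [13, 20].

**(T1) Concentration.** If $F$ is convex and $L$-Lipschitz, then $\mathbb P(F(\xi)>\mathbb EF(\xi)+t)\le Ce^{-ct^2/L^2}$. If $F$ is $L$-Lipschitz, then $\mathbb Ee^{t(F(\gamma)-\mathbb EF(\gamma))}\le e^{t^2L^2/2}$.

**(T2) Sudakov–Fernique.** If centered Gaussian processes satisfy $\|X_a-X_b\|_2\le\|Y_a-Y_b\|_2$ for all $a,b$, then $\mathbb E\sup X\le\mathbb E\sup Y$. Also $\mathbb E\sup_{v\in V}\langle\xi,v\rangle\le\sqrt{\pi/2}\,w(V)$.

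**(T3) Talagrand's comparison theorem.** Suppose $\|X_a-X_b\|_p\le L\sqrt p\,|a-b|$ for all $a,b\in V\subset\mathbb R^d$ and $p\ge2$. Then for $a_0\in V$,
$$\Big\|\sup_{a\in V}|X_a-X_{a_0}|\Big\|_p\lesssim L\big(w(V)+\sqrt p\operatorname{diam}V\big).$$

**(T4) Decoupling.** For every matrix $B$ and $p\ge1$, we have $\|\sum_{i\ne j}B_{ij}\xi_i\xi_j\|_p\le4\|\langle\xi,B\xi'\rangle\|_p$.

**(T5) Dilworth and Montgomery-Smith [6].** Let $\mathcal K_p=\{a:|a|_\infty\le1,\ |a|\le\sqrt p\}$. For bounded $V$ and $p\ge2$,
$$\Big\|\sup_{v\in V}|\langle\xi,v\rangle|\Big\|_p\lesssim\mathbb E\sup_{v\in V}|\langle\xi,v\rangle|+\sup_{v\in V,\,a\in\mathcal K_p}\langle a,v\rangle.$$
Here $\sup_{a\in\mathcal K_p}\langle a,v\rangle=\inf_{v=v'+v''}(|v'|_1+\sqrt p\,|v''|)$. By Khintchine's inequality, this quantity bounds $\|\langle\xi,v\rangle\|_p$.

## 3. The uncertainty principle

Fix $s$, and put $\delta=s/d$ and $\theta=\delta^{1/25}$. Define
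$$\lambda_0=2^{30}\delta^{-2/5},\qquad\lambda_{k+1}=\lambda_k^{4/3},\qquad\tau_k=\lambda_k/\sqrt d,\qquad\eta_k=\lambda_k^{-1/10},$$
$$\ell_k=\eta_k\tau_k,\qquad\mu_k=\tau_{k+1}/\eta_k,\qquad n_k=\lfloor d\lambda_k^{-3.1}\rfloor.$$
Then $\sum_k\eta_k\lesssim\theta$. Let $K\ge0$ be the least integer with $\tau_{K+1}\ge1$.

Write $\operatorname{clip}_\tau(t)=\max(-\tau,\min(t,\tau))$. For $0\le k\le K$, define a band and a slightly wider window:
$$\psi_k=\operatorname{clip}_{\tau_{k+1}}-\operatorname{clip}_{\tau_k},\qquad\omega_k=\operatorname{clip}_{\mu_k}-\operatorname{clip}_{\ell_k}.$$
Put $\rho=\sum_k\psi_k$. All these functions are odd, nondecreasing and 1-Lipschitz. For $|a|\le1$ we have $a=\operatorname{clip}_{\tau_0}(a)+\rho(a)$, and
$$|\psi_k(a)|_\infty\le\tau_{k+1},\qquad|\psi_k(a)|_1\le\tau_k^{-1},\qquad\#\operatorname{supp}\psi_k(a)\le\tau_k^{-2}.\tag{2}$$
Since $|t-\omega_k(t)|\le\ell_k+t^2/\mu_k$, it follows that
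$$|\langle\psi_k(a),h-\omega_k(h)\rangle|\le2\eta_k\qquad(|a|,|h|\le1).\tag{3}$$

### 3.1 Small families of test vectors

Call the $2d$ vectors $e_j,He_j$ *atoms*. A vector $h$ with $|h|\le1$ is *$k$-simple* if either

1. $h$ lies in the span of at most $n_k$ atoms, or
2. $h=Hb$ with $|b|_1\le\sqrt d\,\lambda_k^{-3/4}$.

**Lemma 4.** There is a set $\mathcal G_k\subset[-\mu_k,\mu_k]^d$ containing $0$, with $\log\#\mathcal G_k\lesssim n_k\log\lambda_k$, such that $\operatorname{dist}(\omega_k(h),\mathcal G_k)\lesssim\eta_k$ for every $k$-simple $h$.

*Proof.* Drop the index $k$. If $n=0$, then $\sqrt d<\lambda^{1.55}$. Every simple $h$ then has $|h|_\infty\le\lambda^{-3/4}\le\ell$, so $\mathcal G=\{0\}$ works.

Let $n\ge1$, so that $d/n\le2\lambda^{3.1}$. In each span of $n$ atoms, take an $\eta$-net, containing $0$, of the ball of radius $\lambda$. Let $\mathcal G$ be the image under $\omega$ of the union of these nets. Its size is at most $(2ed/n)^n(3\lambda/\eta)^n$, as required. This handles vectors of the first type.

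Let $h=Hb\neq0$ be of the second type. Let $\tilde h$ be the average of $n$ independent copies of $|b|_1\operatorname{sign}(b_i)He_i$, where $i$ is chosen with probability $|b_i|/|b|_1$. Then $z=\tilde h-h$ is centered. Hoeffding's inequality gives
$$\|z_j\|_{20}\lesssim\lambda^{-3/4}/\sqrt n\lesssim\lambda^{0.8}/\sqrt d=\eta\ell.$$

At most $4/\ell^2$ coordinates have $|h_j|>\ell/2$. They contribute $O(\eta^2)$ to $\mathbb E|\omega(h)-\omega(\tilde h)|^2$. At any other coordinate, both $\omega(h_j)$ and $\omega(\tilde h_j)$ vanish unless $|z_j|>\ell/2$. These coordinates contribute at most
$$\sum_j(2/\ell)^{18}\,\mathbb Ez_j^{20}\lesssim d\ell^2\eta^{20}=\eta^2.$$

Also $\mathbb E|\tilde h|^2\le1+d\lambda^{-3/2}/n\le3\lambda^{1.6}$. By Markov's inequality, some realization satisfies both $|\tilde h|\le\lambda$ and $|\omega(h)-\omega(\tilde h)|\lesssim\eta$. This realization is within $\eta$ of a net point. ∎

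For $|a|\le1$ define
$$\Gamma(a)=\sup\Big\{\sum_k\langle\psi_k(a),\omega_k(h_k)\rangle:\ h_k\text{ is }k\text{-simple},\ \sum_k|\omega_k(h_k)|^2\le4\Big\}.$$
Taking every $h_k=0$ shows that $\Gamma(a)\ge0$.

### 3.2 The tests detect correlation between peaks

The following lemma is deterministic.

**Lemma 5.** If $|a|,|b|\le1$, then $\langle\rho(a),H\rho(b)\rangle\lesssim\Gamma(a)+\Gamma(b)+\theta$.

*Proof.* Put $a_k=\psi_k(a)$ and $b_k=\psi_k(b)$, both taken to be zero for $k\notin[0,K]$. Split each of $\sum a_k$ and $\sum b_k$ by the residue of $k$ modulo 3. It suffices to bound nine inner products $\langle A,HB\rangle$ of the form
$$A=\sum_{i\in\mathbb Z}a_{k_i},\qquad B=\sum_{i\in\mathbb Z}b_{l_i},\qquad k_i=k_0+3i,\quad l_i=l_0+3i,\quad|k_0-l_0|\le1.$$
All bands of a given coordinate have the same sign. Hence $\sum_i|a_{k_i}|^2\le|A|^2\le1$, and likewise for $B$.

Put $y_i=a_{k_i}+Hb_{l_i}$ and $y=\sum_iy_i=A+HB$. If $y=0$, the inner product is nonpositive. Otherwise put $f=y/|y|$. Let $\Theta=\Gamma(a)+\Gamma(b)+C\theta$ with $C$ sufficiently large.

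*Step 1: neighboring bands.* When $k_i,l_i\in[0,K]$, the vector $Hb_{l_i}$ is $k_i$-simple, by (2) and $l_i\ge k_i-1$. The squared norms of these vectors sum to at most 1. So (3) gives $\sum_i\langle a_{k_i},Hb_{l_i}\rangle\le\Theta$. Therefore $\Lambda=(\sum_i|y_i|^2)^{1/2}$ satisfies
$$\Lambda^2\le|A|^2+|B|^2+2\Theta.\tag{4}$$

*Step 2: nested subspaces.* We define coordinate sets $J_i,I_i$ by downward induction, starting with empty sets for large $i$. Put
$$F_i=\operatorname{span}\big(\{e_j:j\in J_i\}\cup\{He_j:j\in I_i\}\big),$$
and let $f_i$ be the orthogonal projection of $f$ onto $F_i$.

Given $J_{i+1}$ and $I_{i+1}$, let $h_i$ be $f_{i+1}$ with its coordinates in $J_{i+1}$ set to zero. Put
$$E_i=\{j:|h_i(j)|>\ell_{k_i}\},\qquad J_i=J_{i+1}\cup E_i\cup\operatorname{supp}a_{k_i},$$
where $E_i=\emptyset$ if $k_i\notin[0,K]$. Define $I_i$ in the same way, using $Hf_{i+1}$, $I_{i+1}$, $\ell_{l_i}$ and $b_{l_i}$.

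Then $y_i\in F_i$. The differences $\Delta_i=f_i-f_{i+1}$ are orthogonal, so $\sum_i|\Delta_i|^2\le1$.

Let $k\in\{k_i,l_i\}\cap[0,K]$. Only bands of index at least $k+2$ contribute to $F_{i+1}$. Hence
$$\#J_{i+1}+\#I_{i+1}\le2\sum_{r\ge k+2}(\tau_r^{-2}+\ell_r^{-2})\le8d\lambda_{k+2}^{-1.8}=8d\lambda_k^{-3.2}\le d\lambda_k^{-3.1}.$$
The left side is an integer, so it is at most $n_k$.

*Step 3: the projections give admissible tests.* Consider those $i$ with $k_i\in[0,K]$. Since $h_i\in F_{i+1}$ and $|h_i|\le1$, the vector $h_i$ is $k_i$-simple. The sets $E_i$ are pairwise disjoint. For $j\in E_i$ we have $e_j\in F_i$, so $f_i(j)=f(j)$, and therefore $h_i(j)=f(j)-\Delta_i(j)$. Thus
$$\sum_i|\omega_{k_i}(h_i)|^2\le\sum_i\sum_{j\in E_i}h_i(j)^2\le2|f|^2+2\sum_i|\Delta_i|^2\le4.$$
Moreover,
$$|\langle a_{k_i},f_{i+1}-h_i\rangle|\le\tau_{k_i+1}\sqrt{n_{k_i}}\le\eta_{k_i}.$$
Together with (3), these bounds give $\sum_i\langle a_{k_i},f_{i+1}\rangle\le\Gamma(a)+3\sum_k\eta_k$.

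Since $H$ permutes the atoms, the same argument applies to $\sum_i\langle b_{l_i},Hf_{i+1}\rangle$. Hence $\sum_i\langle y_i,f_{i+1}\rangle\le\Theta$.

*Step 4: conclusion.* Since $y_i\in F_i$,
$$|y|=\sum_i\langle y_i,f_i\rangle=\sum_i\langle y_i,f_{i+1}\rangle+\sum_i\langle y_i,\Delta_i\rangle\le\Theta+\Lambda.$$
Both $|y|$ and $\Lambda$ are at most 2, so $|y|^2\le\Lambda^2+4\Theta$. By (4),
$$2\langle A,HB\rangle=|y|^2-|A|^2-|B|^2\le6\Theta.\qquad∎$$

### 3.3 Random signs make every test small

**Lemma 6.** With probability at least $1-C\exp(-cd^{4/75})$, we have $\sup_{x\in\Sigma_s}\Gamma(DHx)\lesssim\theta$.

*Proof.* Write $D=\operatorname{diag}(\xi)$. Let $\sigma$ be a large absolute constant. Let $\mathcal P$ be the set of sequences $g=(g_0,\dots,g_K)$ with $g_k\in\mathcal G_k$ and $\sum_k|g_k|^2\le\sigma^2$. For $u\in H\Sigma_s$ and $g\in\mathcal P$, put
$$v(u,g)=\sum_k\psi_k(u)\odot g_k,\qquad Z=\sup_{u,g}\langle\xi,v(u,g)\rangle.$$
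By Lemma 4 and the oddness of $\psi_k$, the supremum in the statement is at most $Z+C\theta$. We show that $\mathbb EZ\lesssim\theta$, and then apply concentration.

*Step 1: comparison with a process on a tree.* Call a suffix $g_{\ge k}=(g_k,\dots,g_K)$ of some $g\in\mathcal P$ a *node of level $k$*. Its parent is $g_{\ge k+1}$, and the root is the empty suffix. By Lemma 4, the number $M_k$ of nodes of level $k$ satisfies $\log M_k\lesssim d\lambda_k^{-3.1}\log\lambda_k$. Hence
$$\tau_{k+1}\sqrt{\log M_k}\le\mu_k\sqrt{\log M_k}\lesssim\lambda_k^{-7/60}\sqrt{\log\lambda_k}\lesssim\eta_k.\tag{5}$$

Give each node $\nu$ a standard Gaussian vector $\gamma^\nu$ and a standard Gaussian scalar $\zeta^\nu$, all independent. Define
$$Y_{u,g}=\Big\langle u,\sum_k\gamma^{g_{\ge k}}\odot g_k\Big\rangle+\sqrt2\,\sigma\sum_k\tau_{k+1}\zeta^{g_{\ge k}}.$$

Given $(u,g)$ and $(u',g')$, let $r$ be the largest index with $g_r\ne g'_r$, or $r=-1$ if $g=g'$. The scalar inequalities
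$$\sum_k|\psi_k(t)-\psi_k(t')|\le|t-t'|,\qquad\sum_{k\le r}|\psi_k(t)|\le\tau_{r+1}$$
give
$$|v(u,g)-v(u',g')|\le\Big(\sum_{k>r}|(u-u')\odot g_k|^2\Big)^{1/2}+2\sigma\tau_{r+1}\mathbf 1_{r\ge0}.$$
The two sequences share exactly their nodes of level greater than $r$. Thus
$$\|Y_{u,g}-Y_{u',g'}\|_2^2\ge\sum_{k>r}|(u-u')\odot g_k|^2+4\sigma^2\tau_{r+1}^2\mathbf 1_{r\ge0}.$$
By (T2), $\mathbb EZ\lesssim\mathbb E\sup Y$.

For a node $\nu=g_{\ge k}$, put $h_\nu=H\sum_{l\ge k}\gamma^{g_{\ge l}}\odot g_l$. Bounding the scalar part of $Y$ level by level with (5), we obtain
$$\mathbb EZ\lesssim\theta+\mathbb E\max_{g\in\mathcal P}|h_g|_{(s)}.\tag{6}$$

*Step 2: a potential on the tree.* Let $t=\sigma\sqrt{2\log(1/\delta)/d}$, and define
$$\Psi(h)=\operatorname{dist}(h,[-t,t]^d)=\Big(\sum_j(|h_j|-t)_+^2\Big)^{1/2}.$$
This function is convex and 1-Lipschitz, and $|h|_{(s)}\le t\sqrt s+\Psi(h)$. For $\nu=g_{\ge k}$, put
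$$\sigma_\nu^2=\sigma^2-\sum_{l\ge k}|g_l|^2\ge0,\qquad N_\nu=\Big(\mathbb E_\gamma\Psi\big(h_\nu+\sigma_\nu\gamma/\sqrt d\big)^2\Big)^{1/2},$$
where $\gamma$ is a fresh Gaussian vector. Jensen's inequality gives $\Psi(h_\nu)\le N_\nu$. Since $\mathbb E(|\gamma_1|-L)_+^2\le e^{-L^2/2}$ for $L\ge0$, we have $N_{\rm root}\le\sigma\sqrt\delta$.

Let $\nu=g_{\ge k}$ have parent $\nu'$, and condition on the Gaussian vectors of its proper ancestors. Every coordinate of $h_\nu-h_{\nu'}=H(\gamma^\nu\odot g_k)$ is centered Gaussian with variance $|g_k|^2/d$. Since $\Psi^2$ is a sum over coordinates, its expectation depends only on the laws of the individual coordinates. Therefore
$$\mathbb E_{\gamma^\nu}N_\nu^2=N_{\nu'}^2,\qquad\text{and so}\qquad\mathbb E_{\gamma^\nu}N_\nu\le N_{\nu'}.$$

As a function of $\gamma^\nu$, the quantity $N_\nu$ is $\mu_k$-Lipschitz. By (T1), $\mathbb Ee^{q(N_\nu-N_{\nu'})}\le e^{q^2\mu_k^2/2}$ for all $q>0$. Consequently,
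$$\mathbb E\max_{\nu\text{ of level }k}(N_\nu-N_{\nu'})\le\mu_k\sqrt{2\log M_k}\lesssim\eta_k.$$
Summing over the levels gives
$$\mathbb E\max_g|h_g|_{(s)}\le t\sqrt s+\sigma\sqrt\delta+C\sum_k\eta_k\lesssim\theta.$$
By (6), $\mathbb EZ\lesssim\theta$.

*Step 3: concentration.* If every $n_k$ is zero, then $Z=0$. Otherwise let $r\le K$ be the largest index with $n_r\ge1$. Then $g_k=0$ for $k>r$, and $\lambda_r\le d^{10/31}$. So
$$|v(u,g)|\le\sigma\tau_{r+1}\le\sigma d^{40/93-1/2}\le\sigma d^{-1/15}.$$
Thus $Z$ is a convex, $\sigma d^{-1/15}$-Lipschitz function of $\xi$. Apply (T1) with deviation $\theta\ge d^{-1/25}$, noting that $2/15-2/25=4/75$. ∎

### 3.4 Proof of Theorem 3

For $x,y\in\Sigma_s$, put $a=DHy$ and $b=D'Hx$. Then
$$\langle Qx,y\rangle=\langle\operatorname{clip}_{\tau_0}(a),Hb\rangle+\langle H\rho(a),\operatorname{clip}_{\tau_0}(b)\rangle+\langle\rho(a),H\rho(b)\rangle.$$
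By Lemmas 5 and 6, the last term is at most $C\theta$ for all $x,y$, except with probability $C\exp(-cd^{4/75})$.

For fixed $x,y$, the first term is, conditionally on $D'$, a Rademacher sum of variance at most $\tau_0^2$. The same holds for the second term, conditionally on $D$. Both terms are 1-Lipschitz in each of $x$ and $y$.

The set $\Sigma_s$ has a $\delta$-net of size at most $(3e/\delta^2)^s$. By Hoeffding's inequality and a union bound over pairs of net points, both terms are uniformly at most
$$2\delta+C\tau_0\sqrt{s\log(3e/\delta^2)}+\theta\lesssim\delta^{1/10}\sqrt{\log(e/\delta)}+\theta\lesssim\theta,$$
except with probability $2\exp(-\theta^2/(2\tau_0^2))\le2\exp(-cd^{3/25})$.

A union bound over $s$ gives total failure probability at most $Cd\exp(-cd^{4/75})$. Since $4/75>1/20$, this is at most $\pi_d/16$ for all $d$ above an absolute constant. For smaller $d$, every orthogonal matrix satisfies (1) once $C_0$ is large enough. ∎

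## 4. From uncertainty to subgaussian marginals

For a matrix $B$, put $[B]_p=\sup_{a,b\in\mathcal K_p}\langle a,Bb\rangle$. Applying (T5) first in $\xi$ and then in $\xi'$ gives
$$\|\langle\xi,B\xi'\rangle\|_p\le\Big\|\sup_{a\in\mathcal K_p}\langle a,B\xi'\rangle\Big\|_p\lesssim\sqrt p\,\|B\|_F+[B]_p.\tag{7}$$
This is a form of Latała's estimate for Rademacher chaos [7].

Let $0<\beta\le1/2$. Call a random orthogonal matrix $R$ *$\beta$-mixing* if its law is invariant under left and right multiplication by diagonal sign matrices, and
$$\|\langle Rx,y\rangle\|_p\lesssim(p/d)^\beta\qquad(|x|=|y|=1,\ p\ge2).$$
It suffices to check the inequality for integers $2\le p\le d$. We use only five values of $\beta$, so all constants remain absolute.

The norm $|z|_{(s)}$ is at most twice the maximum of $\langle z,v\rangle$ over a fixed set of at most $(5ed/s)^s$ unit vectors $v$. Taking moments of order $p+s\log(5ed/s)$ shows that a $\beta$-mixing matrix satisfies
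$$\big\||Rx|_{(s)}\big\|_p\lesssim\Big(\frac{p+s\log(ed/s)}d\Big)^\beta\qquad(|x|=1).\tag{8}$$
The same holds for $R^{\mathsf T}$.

**Lemma 7.**

(a) If a fixed orthogonal matrix $Q$ satisfies (1), then $DQD'$ is $\frac1{27}$-mixing.

(b) If $R,R'$ are independent and $\beta$-mixing, then $RHR'$ is $\min(1/2,\,1.95\beta)$-mixing.

*Proof.* Sign invariance is clear in both cases.

(a) Write $x=x'+x''$, where $x'$ keeps the $s$ largest coordinates in absolute value. Then $|x''|_\infty\le s^{-1/2}$. Split $y$ likewise. With $R=DQD'$,
$$\langle Rx,y\rangle=\langle Rx',y'\rangle+\langle Rx'',y\rangle+\langle Rx',y''\rangle.$$
The first term is bounded in absolute value by (1). Each of the others is conditionally a Rademacher sum of variance at most $1/s$. Hence
$$\|\langle Rx,y\rangle\|_p\lesssim(s/d)^{1/25}+\sqrt{p/s}.$$
Take $s=\lceil d(p/d)^{25/27}\rceil$.

(b) Put $u=R^{\mathsf T}y$ and $v=R'x$. By sign invariance, $\langle RHR'x,y\rangle$ has the law of $\langle\xi,B\xi'\rangle$ with $B=\operatorname{diag}(u)H\operatorname{diag}(v)$. Here $\|B\|_F=d^{-1/2}$. For $a\in\mathcal K_p$ we have $|a\odot u|\le|u|_{(p)}$, so $[B]_p\le|u|_{(p)}|v|_{(p)}$. By (7), (8) and independence,
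$$\|\langle RHR'x,y\rangle\|_p\lesssim\sqrt{\frac pd}+\Big(\frac pd\log\frac{ed}p\Big)^{2\beta}\lesssim\Big(\frac pd\Big)^{\min(1/2,\,1.95\beta)}.\qquad∎$$

For $1\le j\le16$, put
$$Q_j=HD_{4j-2}HD_{4j-1}H,\qquad R_j=D_{4j-3}Q_jD_{4j}.$$
Then $\Phi=\sqrt{d/m}\,P_SHR$, where $R=R_1HR_2H\cdots HR_{16}$. By Theorem 3, all sixteen $Q_j$ satisfy (1) with probability at least $1-\pi_d$.

**From now on, fix any such $Q_1,\dots,Q_{16}$.** The $R_j$ are then independent and $\frac1{27}$-mixing. Since $1.95^4/27>1/2$, four rounds of Lemma 7(b) show that $R$ is $\frac12$-mixing.

## 5. Proof of Theorem 1

**Lemma 8.** For every unit vector $x$ and every $p\ge2$,
$$\big\||\Phi x|^2-1\big\|_p\lesssim\sqrt{p/m}+p/m.$$

*Proof.* Put $y=Rx$ and $A=HP_S^{\mathsf T}P_SH$. Then $A$ is an orthogonal projection of rank $m$ whose diagonal entries all equal $m/d$, and $|\Phi x|^2=(d/m)|Ay|^2$. The unit vector $y$ has the same law as $\xi\odot y$, and
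$$\|\langle y,v\rangle\|_q\lesssim\sqrt{q/d}\,|v|\qquad(q\ge2).\tag{9}$$
Let $V$ be the unit ball of the range of $A$.

If $p\ge m$, a $1/2$-net of $V$ and (9) give $\||Ay|\|_{2p}\lesssim\sqrt{p/d}$, which suffices. So assume that $p\le m$, and without loss of generality that $p$ is an integer.

*Step 1: reduction to two estimates.* Put $B=\operatorname{diag}(y)A\operatorname{diag}(y)$. Its trace is $m/d$, so $|Ay|^2-m/d$ has the law of $\sum_{i\ne j}B_{ij}\xi_i\xi_j$. Define the seminorm
$$N(z)=\sup_{a\in\mathcal K_p}|A(a\odot z)|=\sup_{a\in\mathcal K_p,\,v\in V}\langle a\odot v,z\rangle.$$
Then $[B]_p\le N(y)^2$.

Condition on $y$. Let $y_1^*\ge y_2^*\ge\cdots$ be its ordered absolute coordinates, and let $I$ index the largest $p$ of them. Write
$$\langle\xi,B\xi'\rangle=\langle\xi_I,B\xi'\rangle+\langle\xi_{I^c},B\xi'_I\rangle+\langle\xi_{I^c},B\xi'_{I^c}\rangle.$$
Since $\xi_I,\xi'_I\in\mathcal K_p$, each of the first two terms has $L_p$ norm at most $[B]_p$. To the third we apply (7), using
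$$\sum_{i,j\notin I}y_i^2y_j^2A_{ij}^2\le\sum_{i\notin I}y_i^4\sum_jA_{ij}^2=\frac md\sum_{i>p}(y_i^*)^4.$$
By (T4), after integrating over $y$,
$$\Big\||Ay|^2-\frac md\Big\|_p\lesssim\sqrt{\frac{pm}d}\,\Big\|\sum_{i>p}(y_i^*)^4\Big\|_{p/2}^{1/2}+\|N(y)\|_{2p}^2.\tag{10}$$

*Step 2: the fourth powers.* We have $y_i^*\le|y|_{(i)}/\sqrt i$. For $i>p$, (8) therefore gives $\|y_i^*\|_{2p}\lesssim\sqrt{\log(ed/i)/d}$. Thus
$$\Big\|\sum_{i>p}(y_i^*)^4\Big\|_{p/2}\lesssim d^{-2}\sum_{i\le d}\log^2(ed/i)\lesssim1/d.$$

*Step 3: the seminorm.* We first bound $\mathbb EN(\gamma)$. Let $L=2\sqrt{\log(em/p)}$, and write $\gamma=\gamma'+\gamma''$ with $\gamma''_j=\gamma_j\mathbf 1_{|\gamma_j|>L}$. Then
$$N(\gamma')\le L\sqrt p,\qquad\mathbb E(\gamma_1'')^2\lesssim e^{-L^2/4}\le p/m.$$

The function $\chi(t)=\sup_{|a|\le1}(at-a^2/(2\sqrt p))$ is 1-Lipschitz and satisfies $0\le\chi(t)\le\sqrt p\,t^2/2$. By its definition,
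$$N(\gamma'')\le\sqrt p/2+\sup_{v\in V}\sum_j\chi(\gamma_j''v_j).$$
For each $v\in V$, the sum has mean at most $\sqrt p/2$. Symmetrization and contraction give
$$\mathbb EN(\gamma'')\le\sqrt p+2\,\mathbb E|A(\xi\odot\gamma'')|\le\sqrt p+2\sqrt{m\,\mathbb E(\gamma_1'')^2}\lesssim\sqrt p.$$
So $\mathbb EN(\gamma)\lesssim\sqrt{p\log(em/p)}$.

The vectors $a\odot v$ lie in the unit ball and include $0$. By (9) and (T3),
$$\|N(y)\|_{2p}^2\lesssim\frac{p\log(em/p)}d\lesssim\frac{\sqrt{pm}}d.$$
Both terms in (10) are therefore $O(\sqrt{pm}/d)$. Multiplying by $d/m$ proves the lemma. ∎

To pass to arbitrary sets we use the increment method of [14, 18]. We claim that for unit vectors $x,x'$ and all $p\ge2$,
$$\big\||\Phi x|-|\Phi x'|\big\|_p\lesssim\sqrt{p/m}\,|x-x'|.\tag{11}$$

For $p\ge m$, bound the difference by $|\Phi(x-x')|$ and apply Lemma 8.

For $p\le m$, distinguishing the cases $|\Phi x|\ge1/2$ and $|\Phi x|<1/2$ gives
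$$\big||\Phi x|-|\Phi x'|\big|\le2|\langle\Phi(x-x'),\Phi(x+x')\rangle|+2|\Phi(x-x')|\,\big||\Phi x|^2-1\big|.$$
Lemma 8 and polarization give $\|\langle\Phi a,\Phi b\rangle\|_p\lesssim\sqrt{p/m}\,|a||b|$ whenever $a\perp b$. This bounds the first term. The second is bounded by Cauchy–Schwarz and Lemma 8 at order $2p$. This proves (11).

For $t\geq0$ we have $|t-1|\le\min(|t^2-1|,|t^2-1|^{1/2})$. So Lemma 8 also gives $\||\Phi x_0|-1\|_p\lesssim\sqrt{p/m}$ for any $x_0\in T$. By (11) and (T3),
$$\Big\|\sup_{x\in T}\big||\Phi x|-1\big|\Big\|_p\lesssim\frac{w(T)+\sqrt p}{\sqrt m}.$$
Apply Markov's inequality with $p=\max(2,u^2)$. Adding the probability $\pi_d$ that some $Q_j$ violates (1) completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** The normalized differences of $n$ points have Gaussian width $O(\sqrt{\log n})$. The $s$-sparse unit vectors have width $O(\sqrt{s\log(ed/s)})$. These facts give (a) and (b).

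For the last assertion, let $m=\lceil C\varepsilon^{-2}\log n\rceil$. If $m\ge d$, use the identity. If $m\le d^{1/4}$, use the transform of Ailon and Liberty [2] quoted in Section 1. In the remaining case $\log d\le4\log m$, so (a) suffices. ∎

## 6. Three rounds do not suffice

**Proposition 9.** Fix $L>0$ and a power of two $M$. There is a power of two $\kappa\ge M$ with the following property. Put $s=d/\kappa$ and $m=Ms$, and let $S$ consist of the first $m$ coordinates. There is a set $X$ of at most $4^s$ unit vectors such that, with probability tending to 1 as $d\to\infty$,
$$\max_{x\in X}\sqrt{d/m}\,|P_SHD_1HD_2HD_3x|\ge L.$$

*Proof.* Put $t=L\sqrt M$, and choose $\kappa$ with $1/\kappa<\mathbb P(|\gamma_1|>t)$. Identify coordinates with $\mathbb F_2^{\log_2d}$. The first $s$ coordinates form a subspace $W\subset S$. The subspace $W^\perp$ has $\kappa$ elements and $s$ cosets.

With probability $1-(1-2^{-\kappa})^s\to1$, all signs of $D_1$ on some coset $U$ equal $+1$. Put $v=H\mathbf 1_U/\sqrt\kappa$. This unit vector has entries $\pm s^{-1/2}$ on $W$, vanishes elsewhere, and satisfies $HD_1Hv=v$. Given $D_1$, the vector $z=HD_2v$ is uniform on the fixed set
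$$\mathcal Z=\{Hb:\ b\in\{\pm s^{-1/2}\}^W\}.$$

Each $\sqrt d\,z_j$ is a normalized sum of $s$ signs. If $i,j$ lie in different cosets of $W^\perp$, then $\sqrt d\,(z_i,z_j)$ has the law of $(Y+Y',Y-Y')/\sqrt2$, where $Y,Y'$ are independent normalized sums of $s/2$ signs. By the central limit theorem and Chebyshev's inequality, the proportion of indices with $\sqrt d\,|z_j|>t$ converges in probability to $\mathbb P(|\gamma_1|>t)$. So, with probability tending to 1, at least $s$ indices have this property.

For each member of $\mathcal Z$, choose a set of its $s$ largest coordinates in absolute value. Let $X$ consist of all vectors with entries $\pm s^{-1/2}$ on one of these sets and zero elsewhere. Then $\#X\le4^s$. On the event above, whatever $D_3$ is, some $x\in X$ satisfies
$$\langle HD_1HD_2HD_3x,v\rangle=\langle D_3x,z\rangle\ge t\sqrt{s/d}.$$
Since $v$ is a unit vector supported in $S$, the claim follows. ∎

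Here $w(X)\le2\sqrt m$ while $L$ is arbitrary, so Theorem 1 fails with three rounds. Adding a round cannot hurt, because Gaussian width is rotation invariant. Hence the least number of rounds for which Theorem 1 holds lies between 4 and 64. We do not determine it.
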